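# OPTIMAL ESTIMATION OF INTEGRATED VOLATILITY UNDER INFINITE VARIATION JUMPS, WITH REGULAR AND POISSON SAMPLING TIMES

Claude

*Autonomous unpublished manuscript*

In high-frequency data, small jumps are hard to tell from Brownian fluctuations, and they limit the accuracy of volatility estimates. When the jumps have activity index $r>1$, the exact minimax rate has been known only for Lévy processes observed on an equidistant grid. We propose an estimator for Poisson sampling times of intensity $n$. It uses pairs of observations at short lags, with a separate bandwidth for each jump size. Its error is of order $n^{-1/2}\vee(\log n/n)^{2(2-r)/(4-r)}$, and we prove that this rate is minimax. Thus root-$n$ estimation is possible exactly when $r<4/3$. We assume no smoothness of the volatility and no particular shape of the jump measure. We do assume that the asymmetry of the jumps varies regularly in time, and this can be dropped when $r\le1$ or $r>8/5$. We also prove that, on a grid, the minimax rate over the semimartingale class of Jacod and Reiss is $n^{-1/2}\vee(\log n/n)^{(2-r)/2}$. For $r\ge 1$ this is slower than their rate for Lévy processes, and no deterministic design improves it.

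**1. Introduction.** We study estimation of the integrated volatility of a process with jumps, from about $n$ observations on a fixed time interval. This is a basic problem of financial econometrics, where one wishes to separate continuous price variation from jump variation. Large jumps are easy to remove. The difficulty comes from the small ones, whose abundance is measured by an index $r<2$ such that their $r$th powers are summable.

Much is known for equidistant observations. The truncated realized variance of Mancini [13] has error of order $n^{-1/2}$ when $r<1$. For $r>1$, Jacod and Reiss [9] proved that no estimator has uniform error of smaller order than $(n\log n)^{-(2-r)/2}$. They attained this bound for Lévy processes. For semimartingales with bounded characteristics their upper bound was $n^{-(2-r)/2+\delta}$, for any $\delta>0$, so the exact rate over that class remained undetermined. Jacod and Todorov [10], Amorino and Gloter [2] and Boniece, Figueroa-López and Han [5] recovered the rate $n^{-1/2}$ beyond $r=1$ by assuming that the small jumps resemble those of a stable process.

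Transactions, however, occur at random times, and to our knowledge the optimal rate in that case has not been found. For diffusions, random sampling was studied by Aït-Sahalia and Mykland [1] and by Chorowski and Trabs [6], and the rates obtained there are those of equidistant sampling.

Our starting point is the work of Li et al. [12] on correlation functions; see also Masry [14]. They showed that Poisson locations supply enough pairs near every lag for kernel estimation, without any increase in the sampling density, and that the variance is then governed by the number of such pairs. We apply this idea to lags far below the mean spacing $1/n$. At those lags one can see jumps that are invisible on a grid. Close pairs also improve variance estimation in regression with random design; see Shen et al. [15] and Aronow and Lopatto [3].

We add three results to this literature. First, we determine the minimax rate on a grid over the full class of [9]. Second, we determine the minimax rate under Poisson sampling, including its logarithmic factor, subject for $1<r\le8/5$ to a condition on jump asymmetry. For every $r>1$, with or without that condition, Poisson sampling beats every deterministic design by a power of $n$. Third, for $r<4/3$ we give an estimator that is asymptotically equivalent to the realized variance of the unobserved continuous part.

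Section 2 describes the model and the estimators, and Section 3 states the results. Section 4 discusses their scope. The Appendix contains the proofs.

**2. Model assumptions and estimators.** The data arise as follows.

- The process $X$ is a real Itô semimartingale on $[0,1]$, with filtration $(\mathcal F_t)$. Relative to the truncation $xI(|x|\le1)$, it has drift $b_t$, squared volatility $c_t$ and jump compensator $F_t(dx)\,dt$, all progressively measurable. Its continuous martingale part is $X^c$. The target is $C=\int_0^1c_t\,dt$.
- Under *grid sampling*, we observe $X_{i/n}$ for $i=0,\ldots,n$.
- Under *Poisson sampling*, $T_1<\cdots<T_N$ are the points of a Poisson process of intensity $n$ on $[0,1]$, independent of $\mathcal F_1$. We put $T_0=0$ and $T_{N+1}=1$, and observe all $(T_i,X_{T_i})$. The gaps are $\tau_i=T_i-T_{i-1}$.

For known constants $0<r<2$ and $A>0$, we assume that

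$$|b_t|+c_t+\int(|x|^r\wedge1)\,F_t(dx)\le A\qquad\text{for all }t.\tag{1}$$

Write $L=\log n$, $F_t(\psi)=\int\psi\,dF_t$ and

$$\rho_n=n^{-1/2}\vee(L/n)^{2(2-r)/(4-r)}.$$

For a function $\psi$ and a bandwidth $h$, define the pair statistic

$$S(\psi,h)=\frac2{n^2h^2}\sum_{1\le i<k\le N}I(T_k-T_i\le h)\,\psi(X_{T_k}-X_{T_i}).\tag{2}$$

An interior instant is straddled, on average, by $n^2h^2/2$ pairs with lag at most $h$. Hence, if $\psi$ vanishes near zero and $h$ is small, (2) estimates $\int_0^1F_t(\psi)\,dt$.

A rough count explains $\rho_n$. A jump of size $v$ stands out only at lags below a multiple of $v^2/L$. There may be $v^{-r}$ such jumps, so some are seen as long as $n^2(v^2/L)^2v^{-r}\ge1$, that is, $v\ge(L/n)^{2/(4-r)}$. Jumps smaller than $v$ contribute at most a multiple of $v^{2-r}$ to the expected quadratic variation.

Large jumps are rare and need a wider bandwidth than small ones, so we treat each size separately. Fix an even smooth function $\chi$ with $0\le\chi\le1$, equal to one on $[-1,1]$ and zero outside $[-2,2]$. Let $f_v(x)=x^2\chi(x/v)$ and $K=\max(96A,1)$. For $1\le r<2$, choose a target accuracy $\varepsilon$ with

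$$\rho_n\le\varepsilon\le n^{-2(2-r)/(8-3r)},\tag{3}$$

and set

$$v_j=2^j\varepsilon^{1/(2-r)},\qquad h_j=\frac{v_j^{2-r/2}}{Kn\varepsilon},\qquad J=\min\{j\ge0:v_j^{2-r/2}\ge(n\varepsilon)^{-1}\}.\tag{4}$$

Let $\psi_j=f_{v_{j+1}}-f_{v_j}$ for $j<J$, and let $\psi_J=f_{v_J}$. Our estimator is

$$\widehat C(\varepsilon)=S(\psi_J,h_J)-\sum_{j=0}^{J-1}S(\psi_j,h_j).\tag{5}$$

The first term estimates $C$ plus the variation of the jumps below $v_J$. The other terms remove that variation, one scale at a time. Telescoping with a different sample size at each level is familiar from multilevel Monte Carlo (Giles [7]). When $r<1$, we use the estimator for $r=1$.

For inference, it is convenient to use consecutive increments in the first term. Define

$$\widetilde C=\sum_{i=1}^{N+1}\psi_J(X_{T_i}-X_{T_{i-1}})-\sum_{j=0}^{J-1}S(\psi_j,h_j),\tag{6}$$

where (4) is evaluated at $r=4/3$ and $\varepsilon=(L/n)^{1/2}$, whatever the true index.

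**3. Asymptotic results.** We use the following definitions and conditions.

1. $\mathcal S_r$ is the class of all Itô semimartingales satisfying (1). It is the class of [9]. Its subclass of Lévy processes is $\mathcal L_r$.
2. Let $D_t(x)=F_t\{(x,1]\}-F_t\{[-1,-x)\}$. The class $\mathcal S_r^0$ consists of the members of $\mathcal S_r$ for which
$$E\left\{\int_0^1x^{r-1}|D_t(x)-D_s(x)|\,dx\right\}^2\le A^2|t-s|\qquad\text{for all }s,t.\tag{7}$$
3. For a class $\mathcal C$, the minimax risk $\inf_{\widehat C}\sup_{X\in\mathcal C}E|\widehat C-C|$ is denoted by $R_n^G(\mathcal C)$ under grid sampling and by $R_n^P(\mathcal C)$ under Poisson sampling.
4. The numbers $r$ and $A$ are fixed and $n\to\infty$. Constants in $\lesssim$ and $\asymp$ depend only on $r$, $A$ and $\chi$.

Condition (7) does not restrict the drift, the volatility or the symmetric part of $F_t$. It holds if $F_t$ is symmetric on $[-1,1]$, and also if $F_t$ does not depend on $t$. In particular, $\mathcal L_r\subset\mathcal S_r^0\subset\mathcal S_r$. For suitable $A$, it also covers $F_t=a_tF$ with a bounded random intensity satisfying $E(a_t-a_s)^2=O(|t-s|)$.

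Theorem 1 concerns deterministic times, and Theorems 2 and 3 concern Poisson times.

THEOREM 1. *For $0<r<2$,*

$$R_n^G(\mathcal S_r)\asymp R_n^G(\mathcal S_r^0)\asymp n^{-1/2}\vee(L/n)^{(2-r)/2}.$$

*The lower bound holds uniformly over all deterministic designs $0=t_0<\cdots<t_n=1$.*

THEOREM 2. (a) *For $0<r<2$,*

$$R_n^P(\mathcal L_r)\asymp R_n^P(\mathcal S_r^0)\asymp\rho_n,$$

*and $\widehat C(\rho_n)$ attains this rate.*

(b) *If $r\le1$ or $r>8/5$, the same is true over $\mathcal S_r$.*

(c) *If $1<r<8/5$, then $R_n^P(\mathcal S_r)\lesssim n^{-3(2-r)/(10-4r)}$. If $r=8/5$, then $R_n^P(\mathcal S_r)\lesssim\rho_nL^{1/2}$.*

THEOREM 3. *Let $X_t^*=\int_0^tb_u\,du+X_t^c$ and $RV^*=\sum_{i=1}^{N+1}(X^*_{T_i}-X^*_{T_{i-1}})^2$. For every $r<4/3$,*

$$\sup_{X\in\mathcal S_r^0}n^{1/2}E|\widetilde C-RV^*|\to0.$$

COROLLARY 1. *Over $\mathcal S_r^0$, the rate $n^{-1/2}$ is attainable on a grid if and only if $r<1$, and under Poisson sampling if and only if $r<4/3$. For every $1<r<2$, the minimax risk over $\mathcal S_r$ under Poisson sampling is smaller, by a positive power of $n$, than under any deterministic design with $n$ intervals.*

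REMARK. By Theorem 3, the root-$n$ central limit theorems for the realized variance of continuous processes, such as those of Hayashi, Jacod and Yoshida [8], carry over to $\widetilde C$ with no change in variance. The results for $\mathcal S_r$ and $\mathcal S_r^0$ also extend to an inhomogeneous intensity $ng(t)$, where $g$ is a known positive Lipschitz density on $[0,1]$. Indeed, the time change $t\mapsto\int_0^tg$ makes the sampling homogeneous, preserves $C$, and affects (1) and (7) only through $A$.

**4. Discussion.** The gain from random times can be large. At $r=3/2$, and apart from logarithms, the minimax error over $\mathcal S_r^0$ is $n^{-1/4}$ on a grid and $n^{-2/5}$ under Poisson sampling.

The upper bound in Theorem 1 is a routine analysis of truncated realized variance; the new part is the lower bound. It constructs a continuous martingale with bounded volatility whose observations have exactly the same law as those of a process with jumps of size about $(L/n)^{1/2}$. This volatility changes within each sampling interval, which is impossible for a Lévy process. For $r>1$, the resulting risk exceeds the Lévy rate of [9] by a factor of order $L^{2-r}$.

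One case is not settled here. Under Poisson sampling, without (7) and for $1<r\le8/5$, the upper bound of Theorem 2(c) does not match the lower bound $\rho_n$. The obstacle is that the direction of a jump may then depend on the Brownian increment just before it. We have also assumed throughout that the sampling times are independent of the process and that there is no measurement error.

## APPENDIX: PROOFS

Section A.1 treats a single increment, and Section A.2 treats sums over Poisson pairs. Section A.3 contains the constructions for the lower bounds. The theorems and the corollary are then proved in Section A.4.

For $r<1$ we have $\mathcal S_r\subset\mathcal S_1$ and $\mathcal S_r^0\subset\mathcal S_1^0$. In Sections A.1 and A.2 we therefore take $1\le r<2$ and $X\in\mathcal S_r$. We set $\iota=0$ if (7) holds, and $\iota=1$ otherwise. The symbol $E_s$ denotes expectation given $\mathcal F_s$, with the sampling times held fixed.

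**A.1. A single increment.** Fix $s<t$ with $t-s\le h\le1$, and fix $0<v\le1/4$. For $u\in[s,t]$, let

$$Y_u=X_u-X_s,\qquad U_u=X_u^*-X_s^*,\qquad Z_u=Y_u-U_u.$$

Put $e(h,v)=\exp\{-v^2/(32Ah)\}$. By (1),

$$q_u(v):=\int\left(1\wedge\frac{x^2}{v^2}\right)F_u(dx)\le Av^{-r},\qquad\int_{v<|x|\le1}|x|\,F_u(dx)\le Av^{1-r}.\tag{8}$$

LEMMA A.1. *For $u\in[s,t]$, we have $E|U_u|^k\lesssim h^{k/2}$ for $k\le6$, and*

$$E(Z_u^2\wedge v^2)\lesssim hv^{2-r},\qquad E(Y_u^2\wedge v^2)\lesssim h,\qquad E(Y_u^4\wedge v^4)\lesssim h^2+hv^{4-r}.$$

*With $Q=E\int_s^tq_u(v)\,du$, we also have*

$$P(|Y_u|>v)\lesssim Q+(hv^{-r})^2+e(h,v).\tag{9}$$

*In particular, $P(|Y_u|>v)\lesssim hv^{-r}+e(h,v)$.*

PROOF. The bound for $U_u$ follows from the Burkholder–Davis–Gundy inequality. Split $Z_u$ into three terms. The compensated jumps of size at most $v$ have second moment at most $v^2Q$. The compensator of the jumps with size in $(v,1]$ is at most $Ahv^{1-r}$ in absolute value. The sum of the jumps larger than $v$ is nonzero with probability at most $Q$. Hence

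$$E(Z_u^2\wedge v^2)\lesssim v^2\{Q+(hv^{-r})^2\}.\tag{10}$$

The left side is also at most $v^2$, and $Q\le Ahv^{-r}$. This gives the stated moment bound for $Z_u$, and those for $Y_u=U_u+Z_u$ follow.

The exponential inequality for continuous martingales gives

$$P(|U_u|>v/2)\le2e(h,v)+I(Ah>v/4)\lesssim e(h,v)+(hv^{-r})^2.$$

Markov's inequality and (10) bound $P(|Z_u|>v/2)$, which proves (9). The last assertion follows because a probability is at most one. □

LEMMA A.2. *Let $\psi$ be smooth, even and supported in $[-4v,4v]$, with $|\psi^{(k)}|\lesssim v^{2-k}$ for $0\le k\le4$. Suppose that $\psi(x)=ax^2$ on $[-v,v]$, where $a\in\{0,1\}$. Put $\theta_u=ac_u+F_u(\psi)$. Then*

$$E_s\left\{\psi(Y_t)-\int_s^t\theta_u\,du\right\}=E_s\int_s^tb_u\psi'(Y_u)\,du+R,$$

*where the first term on the right has $L^1$ norm $\lesssim h^{3/2}$, and*

$$E|R|\lesssim h\{hv^{-r}+e(h,v)+\iota h^{1/2}v^{1-r}\}.$$

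PROOF. Let $H(y,x)=\psi(y+x)-\psi(y)-x\psi'(y)I(|x|\le1)$ and $G_u(y)=\int H(y,x)F_u(dx)$. For $k=0,1,2$,

$$|\partial_y^kH(y,x)|\lesssim\begin{cases}x^2v^{-k},&|x|\le v,\\ v^{2-k}+|x|v^{1-k}I(|x|\le1),&|x|>v.\end{cases}$$

By (8), $|G_u^{(k)}|\lesssim v^{2-r-k}$. Also, $G_u(0)=F_u(\psi)$. The local martingale in Itô's formula for $\psi(Y_u)$ is bounded, so

$$R=E_s\int_s^t\left[\tfrac12c_u\{\psi''(Y_u)-2a\}+G_u(Y_u)-G_u(0)\right]du.$$

Let $\ell(y)=y\chi(y/v)$ and $\gamma_u=G_u'(0)$. We have $|\psi'(y)|\lesssim|y|\wedge v$, and

$$|\psi''(y)-2a|\lesssim I(|y|>v),\qquad|G_u(y)-G_u(0)-\gamma_u\ell(y)|\lesssim v^{-r}(y^2\wedge v^2).$$

Lemma A.1 now gives the required bounds for all terms except $E_s\{\gamma_u\ell(Y_u)\}$. That term always has $L^1$ norm $\lesssim v^{1-r}h^{1/2}$, which settles the case $\iota=1$.

Suppose that (7) holds. The function $\psi'(x)-2ax$ is odd and vanishes on $[-v,v]$. Therefore

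$$\gamma_u=\int_{|x|\le1}\{\psi'(x)-2ax\}\,F_u(dx)=\int_v^1\{\psi''(x)-2a\}D_u(x)\,dx.$$

Since $1\le(x/v)^{r-1}$ for $x\ge v$, condition (7) gives $E(\gamma_u-\gamma_s)^2\lesssim hv^{2-2r}$. In Itô's formula for $\ell(Y_u)$, the drift is bounded by a multiple of $1+v^{-1}+v^{1-r}$. Hence $|E_s\ell(Y_u)|\lesssim h/v$. By the Cauchy–Schwarz inequality,

$$E|E_s\{\gamma_u\ell(Y_u)\}|\le E|(\gamma_u-\gamma_s)\ell(Y_u)|+E|\gamma_sE_s\ell(Y_u)|\lesssim hv^{1-r}+hv^{-r}.$$

This completes the proof. □

**A.2. Sums over Poisson pairs.** We write $\sum_{(s,t)}$ for a sum over the pairs $(T_i,T_k)$ with $1\le i<k\le N$. Double integrals are over $0<s<t<1$. We use the Mecke formula (Last and Penrose [11], Theorem 4.4): if $\Pi$ is the set of Poisson points and $g\ge0$ is measurable, then

$$E\sum_{(s,t)}g(s,t,\Pi)=n^2\iint Eg(s,t,\Pi\cup\{s,t\})\,ds\,dt.$$

The next two lemmas play the role of the pair calculations in [12].

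LEMMA A.3. *Let $h\lesssim1/n$. Suppose that $m(s,t)$ is $\mathcal F_t$-measurable, that $E_sm(s,t)=0$, and that $m(s,t)=0$ when $t-s>h$. Then*

$$E\Big\{\sum_{(s,t)}m(s,t)\Big\}^2\lesssim n^2\iint Em(s,t)^2\,ds\,dt.$$

PROOF. Condition on $\Pi$, and put $M(s,t)=Em(s,t)^2$. Terms whose intervals have disjoint interiors are orthogonal. For the other terms, use $2mm'\le m^2+m'^2$. The conditional second moment is then at most $\sum_{(s,t)}M(s,t)N_{s,t}^2$, where $N_{s,t}$ counts the points in $[s-h,t+h]$. In the Mecke formula, this count becomes two plus a Poisson variable of mean at most $3nh$, which has bounded second moment. □

LEMMA A.4. *Let $h\lesssim1/n$, and let $\theta_u$ be a measurable process independent of $\Pi$, bounded by a constant $\Theta$. Then*

$$E\left|\frac2{n^2h^2}\sum_{(s,t)}I(t-s\le h)\int_s^t\theta_u\,du-\int_0^1\theta_u\,du\right|\lesssim\frac\Theta{nh^{1/2}}.$$

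PROOF. The first term equals $\int_0^1\Omega(u)\theta_u\,du$, where $\Omega(u)$ is $2(nh)^{-2}$ times the number of pairs with $s<u<t\le s+h$. We have $E\Omega(u)=1$ on $[h,1-h]$, and $E\Omega(u)\le1$ elsewhere.

The number of these pairs is at most the product of the independent counts in $[u-h,u)$ and $(u,u+h]$. Thus $E\Omega(u)^2\lesssim(nh)^{-2}$. Moreover, $\Omega(u)$ and $\Omega(u')$ are independent when $|u-u'|>2h$. Given $\theta$, the variance is therefore $\lesssim\Theta^2/(n^2h)$. The bias is at most $2h\Theta$, which is of smaller order than the stated bound. □

LEMMA A.5. *Suppose that $J\lesssim L$ and, for $0\le j\le J$,*

$$v_j=2^jv_0\le1/4,\qquad n^{-2}\lesssim h_j\lesssim n^{-1},\qquad h_j\le2^{-j/2}v_j^2/(KL).\tag{11}$$

*Define $\psi_j$ as in Section 2, and let*

$$B=\sum_{j=0}^J\left(h_j^{1/2}+h_jv_j^{-r}+\iota h_j^{1/2}v_j^{1-r}\right),\qquad V=\max_{j\le J}\frac{v_j^{2-r/2}}{nh_j}.$$

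*Then*

$$E\Big|\sum_{j<J}S(\psi_j,h_j)-\int_0^1F_u(f_{v_J}-f_{v_0})\,du\Big|\lesssim B+V,\tag{12}$$

$$E\Big|S(\psi_J,h_J)-C-\int_0^1F_u(f_{v_J})\,du\Big|\lesssim B+V+\frac1{nh_J^{1/2}}.\tag{13}$$

PROOF. Lemma A.2 applies to $\psi_j$ with $v=v_j$, taking $a=0$ for $j<J$ and $a=1$ for $j=J$. Let $\theta^j$ be the corresponding process. For a pair $(s,t)$, put

$$w_j=\frac{2I(t-s\le h_j)}{n^2h_j^2},\qquad I_j=\int_s^t\theta_u^j\,du,\qquad\xi_j=\psi_j(X_t-X_s)-I_j.$$

Then $n^2\iint w_j\le2/h_j$ and $n^2\iint w_j^2\le4/(n^2h_j^3)$. By (11) and the choice of $K$, $e(h_j,v_j)\le n^{-3}\lesssim h_j/n$. Decompose

$$S(\psi_j,h_j)-\int_0^1\theta_u^j\,du=\Big\{\sum_{(s,t)}w_jI_j-\int_0^1\theta_u^j\,du\Big\}+\sum_{(s,t)}w_jE_s\xi_j+\sum_{(s,t)}w_j(\xi_j-E_s\xi_j).\tag{14}$$

We first sum (14) over $j<J$. Here $|\theta^j|\lesssim v_j^{2-r}$, and

$$\frac{v_j^{2-r}}{nh_j^{1/2}}\le V(h_jv_j^{-r})^{1/2}\le2^{-j/4}V.\tag{15}$$

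By Lemma A.4, the terms in braces contribute $O(V)$ in $L^1$. By Lemma A.2, the middle terms contribute $O(B)$.

For the last terms, apply Lemma A.3 to $m=\sum_{j<J}w_j(\xi_j-E_s\xi_j)$. Centering does not increase the second moment, so

$$Em^2\le2E\Big(\sum_{j<J}w_jI_j\Big)^2+2E\Big\{\sum_{j<J}w_j\psi_j(X_t-X_s)\Big\}^2.\tag{16}$$

By Minkowski's inequality and (15), the integral of the first term with respect to $n^2\,ds\,dt$ is $O(V^2)$.

For $j<J$, $\psi_j(x)$ vanishes unless $v_j<|x|<4v_j$, so at most two of these functions are nonzero at any $x$. The second term of (16) is thus $\lesssim\sum_{j<J}w_j^2v_j^4P(|X_t-X_s|>v_j)$. Use (9), together with

$$\iint I(t-s\le h)\int_s^tq_u(v)\,du\,ds\,dt\le\frac{h^2}2\int_0^1q_u(v)\,du.$$

The integral of the second term is then at most a constant times

$$V^2\sum_{j<J}\left\{v_j^rE\int_0^1q_u(v_j)\,du+h_jv_j^{-r}+\frac{v_j^r}n\right\}.$$

Summing geometric series on either side of $|x|$ gives $\sum_jv_j^r(1\wedge x^2/v_j^2)\lesssim|x|^r\wedge1$. By (1) and (11), the last display is therefore $O(V^2)$. Since $\sum_{j<J}\psi_j=f_{v_J}-f_{v_0}$, this proves (12).

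For $j=J$, we have $|\theta^J|\lesssim1$, and Lemma A.1 gives $E\xi_J^2\lesssim h_J^2+h_Jv_J^{4-r}$ when $t-s\le h_J$. By Lemmas A.4, A.2 and A.3, respectively, the three terms of (14) have $L^1$ norms of order at most $(nh_J^{1/2})^{-1}$, $B$ and $(nh_J^{1/2})^{-1}+V$. This proves (13). □

We shall also need the mean counting measure of the gaps $\tau_i$. It has density $\{n^2(1-t)+2n\}e^{-nt}\le3n^2e^{-nt}$ on $(0,1)$, and an atom of mass $e^{-n}$ at $1$. In particular, for each fixed $k\ge1$,

$$E\sum_i\tau_i^k=O(n^{1-k}).\tag{17}$$

**A.3. Constructions for the lower bounds.** Let $\phi$, $\Phi$ and $\overline\Phi=1-\Phi$ be the standard normal density, distribution function and tail function. Let $W$ be a Brownian motion.

LEMMA A.6. *Let $G$ be the distribution function with density*

$$g(x)=(1-p)\phi(x)+\tfrac p2\phi(x-a)+\tfrac p2\phi(x+a),$$

*where $a\ge0$ and $0\le p\le\overline\Phi(2a)$. Then $\mathcal T=G^{-1}\circ\Phi$ satisfies $0<\mathcal T'\le\Gamma$, for a universal constant $\Gamma\ge1$.*

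PROOF. All constants in this proof are universal. Recall that $\overline\Phi(y)\asymp\phi(y)/(1+y)$ for $y\ge0$. We claim that

$$1-G(x)\lesssim g(x)/(1+x),\qquad x\ge0.$$

If $x\ge2a$, then $x\pm a\ge x/2$, and the claim holds for each mixture component separately. If $x<2a$, then $1-G(x)\le\overline\Phi(x)+p\le2\overline\Phi(x)$, while $g(x)\ge\phi(x)/2$. This proves the claim.

Now let $z\ge0$ and $x=\mathcal T(z)\ge0$. Shifting a centered normal law cannot increase the probability of $[-x,x]$. Hence $\overline\Phi(z)=1-G(x)\ge\overline\Phi(x)$, and so $z\le x$. It follows that

$$\mathcal T'(z)=\frac{\phi(z)}{g(x)}\lesssim\frac{(1+z)\{1-G(x)\}}{g(x)}\lesssim\frac{1+z}{1+x}\le1.$$

The case $z<0$ follows by symmetry. □

LEMMA A.7. *Let*

$$v=\eta(L/n)^{2/(4-r)},\qquad\lambda=Av^{-r}/2,\qquad\delta=\lambda v^2,\qquad\sigma_0^2=A/4,\qquad\sigma^2=\sigma_0^2+\delta.$$

*Let $X^0=\sigma W$. Let $X^1$ be $\sigma_0W$ plus an independent compound Poisson process of rate $\lambda$, with equally likely jumps $\pm v$. If the constant $\eta>0$ is small enough, then for large $n$ the laws of the two Poisson samples are within $1/2$ in total variation.*

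PROOF. Put $\beta=(2-r)/\{2(4-r)\}$ and $h=16v^2/(\sigma_0^2\beta^2L)$. Then

$$\delta=O\{(L/n)^{4\beta}\},\qquad n^2\delta v^2=O(L^2).\tag{18}$$

Call a gap short if its length is at most $h$. Modify the sample from $X^1$ by deleting all jumps that occur in short gaps. The probability that this changes the sample is at most

$$\lambda E\sum_i\tau_iI(\tau_i\le h)\le\tfrac32\lambda n^2h^2\lesssim\eta^{4-r}.$$

Fix $\eta$ so that this probability is at most $1/4$.

Given the times, both the modified sample and the sample from $X^0$ have independent increments. The squared Hellinger distance is subadditive over products. It therefore suffices to show that the expected sum, over the gaps, of the squared Hellinger distances tends to zero.

On a short gap, we compare centered normal laws with variance ratio $1+O(\delta)$. The expected total contribution is $O(n^2h\delta^2)=O(\delta L)=o(1)$.

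Consider a gap of length $t>h$, and put $\alpha=v/(\sigma t^{1/2})\le\beta L^{1/2}/4$. Since $\lambda t\alpha^2=\delta/\sigma^2$, the variable $X_t^1/(\sigma t^{1/2})$ has moment generating function $\exp\{z^2/2+\omega(z)\}$, where

$$\omega(z)=\lambda t\{\cosh(\alpha z)-1-\alpha^2z^2/2\}.$$

Inversion along the line $\operatorname{Re}z=x$ shows that its density $p_t$ satisfies

$$p_t(x)=\phi(x)\int e^{\omega(x+iy)}\phi(y)\,dy.$$

Let $|x|\le4L^{1/2}$, so that $e^{\alpha|x|}\le n^\beta$. Taylor's formula and the bound $|\cosh\zeta|\le e^{|\operatorname{Re}\zeta|}$ give

$$|\omega(x+iy)|\lesssim\delta\alpha^2n^\beta(x^2+y^2)^2.$$

Also, by (18), for large $n$,

$$\operatorname{Re}\omega(x+iy)\le\lambda t\{\cosh(\alpha x)-1+\alpha^2y^2/2\}\le\frac{\delta}{2\sigma^2}(x^2n^\beta+y^2)\le1+\frac{y^2}4.$$

Since $|e^\omega-1|\le|\omega|\max(1,e^{\operatorname{Re}\omega})$, we obtain $|p_t(x)/\phi(x)-1|\lesssim\delta\alpha^2n^\beta L^2$ on this range. By Chernoff's bound at $z=4L^{1/2}$, both densities have mass $O(n^{-8})$ outside it. Thus

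$$\int(p_t^{1/2}-\phi^{1/2})^2\lesssim\delta^2v^4t^{-2}n^{2\beta}L^4+n^{-8}.$$

Finally, $E\sum_i\tau_i^{-2}I(\tau_i>h)\lesssim n^2/h$. By (18), the expected total contribution of the long gaps is $O(\delta n^{2\beta}L^7+n^{-7})=o(1)$. □

**A.4. Proofs of the main results.** Under each design, the lower bound $n^{-1/2}$ is the usual parametric one. Compare Brownian motions with variances $A/4$ and $(A/4)(1+\eta n^{-1/2})$. The expected sum of the squared Hellinger distances is $O(\eta^2)$, so for small $\eta$ the total variation distance is at most $1/2$. Le Cam's two-point inequality then gives the bound.

PROOF OF THEOREM 1. For the upper bound, use $\sum_if_v(X_{i/n}-X_{(i-1)/n})$ with $v^2=KL/n$. Apply Lemmas A.1 and A.2 with $h=1/n$ and index $r'=r\vee1$. The estimator differs from $C+\int_0^1F_u(f_v)\,du$ by two sums. The sum of the conditional means has $L^1$ norm $\lesssim n^{-1/2}v^{1-r'}\le n^{-1/2}\vee v^{2-r}$. The sum of the martingale differences has second moment $\lesssim n^{-1}+v^{4-r'}\lesssim n^{-1}$. Since $0\le F_u(f_v)\lesssim v^{2-r}$, the upper bound follows.

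For the lower bound, we may assume $r\ge1$. Given any deterministic design, add the points $i/n$; this cannot increase the minimax risk. There are now at most $2n$ intervals, each of length at most $1/n$. Call an interval good if its length is at least $1/(4n)$. The good intervals have total length at least $1/2$.

Choose constants $\sigma,\kappa>0$ with $\sigma^2\Gamma^2\le A/2$ and $9\kappa^2<(2-r)/2$. Put $v=\kappa\sigma(L/n)^{1/2}$ and $\lambda=Av^{-r}/2$.

Let $X^1$ be $\sigma W$ plus the following jumps. In each good interval, the first event, if any, of an independent Poisson clock of rate $\lambda$ produces a jump $\pm v$, with equal probabilities. The compensator is symmetric and satisfies $\int|x|^rF_t(dx)\le A/2$. Thus $X^1\in\mathcal S_r^0$, and its integrated volatility is $\sigma^2$.

On a good interval of length $\Delta$, the increment of $X^1$ divided by $\sigma\Delta^{1/2}$ has the density $g$ of Lemma A.6, with

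$$a=\frac v{\sigma\Delta^{1/2}}\le2\kappa L^{1/2},\qquad p=1-e^{-\lambda\Delta}\le\lambda/n\lesssim n^{-(2-r)/2}.$$

For large $n$, we have $p\le n^{-9\kappa^2}\le\overline\Phi(2a)$ and $p\ge\lambda\Delta/2$. In particular, Lemma A.6 applies.

We now define a continuous martingale $X^0$, using the construction of Bass [4]. Outside the good intervals, it has the increments of $\sigma W$. On a good interval $[s,s+\Delta]$, put $\overline W_u=\Delta^{-1/2}(W_{s+\Delta u}-W_s)$ for $0\le u\le1$, and let

$$X^0_{s+\Delta u}-X_s^0=\sigma\Delta^{1/2}E\{\mathcal T(\overline W_1)\mid\overline W_u\}.$$

The right side vanishes at $u=0$, because $\mathcal T$ is odd. By Itô's formula, the squared volatility is $\sigma^2[E\{\mathcal T'(\overline W_1)\mid\overline W_u\}]^2\le A/2$. Hence $X^0\in\mathcal S_r^0$.

Both processes have independent increments over the design intervals, with the same marginal laws. Their observations therefore have exactly the same distribution. Let $C^0$ be the integrated volatility of $X^0$. By the Itô isometry,

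$$EC^0-\sigma^2=\sum_{\text{good intervals}}pv^2\ge\lambda v^2/4=Av^{2-r}/8.$$

The contributions of the intervals to $C^0$ are independent and bounded by $A\Delta$, so $\operatorname{var}(C^0)\le A^2/n$. For any estimator, the sum of its risks at $X^0$ and $X^1$ is consequently at least

$$Av^{2-r}/8-An^{-1/2}.$$

Since $r\ge1$, we have $n^{1/2}v^{2-r}\to\infty$, and the lower bound follows. By Chebyshev's inequality it also holds in probability, which is the sense used in [9]. □

PROOF OF THEOREM 2. For large $n$, the two processes of Lemma A.7 belong to $\mathcal L_r$. Their integrated volatilities differ by $\delta\asymp(L/n)^{2(2-r)/(4-r)}$. Le Cam's inequality and the parametric bound give $R_n^P(\mathcal L_r)\gtrsim\rho_n$.

For the upper bounds, take $r\ge1$. We first check that (3) and (4) imply (11). The two inequalities in (3) give

$$L/n\le v_0^{2-r/2}\le(n\varepsilon)^{-1}.$$

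Hence $v_J\asymp(n\varepsilon)^{-2/(4-r)}\to0$ and $J\lesssim L$. Also, $h_0\gtrsim n^{-2}$ and $h_J\asymp(n\varepsilon)^{-2}\le1/n$. Since $\varepsilon=v_0^{2-r}$,

$$\frac{h_j}{v_j^2}=\frac{2^{-jr/2}}{Knv_0^{2-r/2}}\le\frac{2^{-j/2}}{KL}.$$

So Lemma A.5 applies. We have $V=K\varepsilon$, $(nh_J^{1/2})^{-1}\asymp\varepsilon$ and $F_u(f_{v_0})\lesssim\varepsilon$. Combining (12) and (13) gives

$$E|\widehat C(\varepsilon)-C|\lesssim\varepsilon+B.$$

We bound the three parts of $B$. First, $\sum_jh_j^{1/2}\lesssim(n\varepsilon)^{-1}\le\varepsilon$. Second,

$$\sum_jh_jv_j^{-r}=(Kn\varepsilon)^{-1}\sum_jv_j^{2-3r/2}.$$

If $r<4/3$, this is $\lesssim(n\varepsilon)^{-1}\le\varepsilon$. If $r\ge4/3$, each of the $O(L)$ terms is at most $h_0v_0^{-r}\le\varepsilon/(KL)$, so the sum is again $O(\varepsilon)$. The choice $\varepsilon=\rho_n$ satisfies (3) for large $n$, and this proves (a).

The third part is present only when $\iota=1$. It equals

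$$B'=\sum_jh_j^{1/2}v_j^{1-r}=(Kn\varepsilon)^{-1/2}\sum_jv_j^{2-5r/4}.$$

Its first term is at most $\varepsilon L^{-1/2}$. Thus $B'\lesssim\varepsilon$ if $r>8/5$, and $B'\lesssim\varepsilon L^{1/2}$ if $r=8/5$. In both cases, take $\varepsilon=\rho_n$.

If $1\le r<8/5$, the last term dominates, and $B'\lesssim(n\varepsilon)^{-3(2-r)/(4-r)}$. This bound equals $\varepsilon$ when $\varepsilon=n^{-3(2-r)/(10-4r)}$. That choice satisfies (3) for large $n$, and it equals $\rho_n=n^{-1/2}$ at $r=1$. Parts (b) and (c) follow. □

PROOF OF THEOREM 3. We may assume $1\le r<4/3$. The tuning in (6) satisfies (11), as just shown, and has

$$v_0=(L/n)^{3/4},\qquad v_J\asymp(nL)^{-3/8},\qquad h_j=\frac{v_j^{4/3}}{K(nL)^{1/2}}.$$

Apply (12) with the true index $r$ and $\iota=0$. Then $B\lesssim(nL)^{-1/2}$ and $V\lesssim(L/n)^{1/2}v_J^{2/3-r/2}$. These two quantities and $F_u(f_{v_0})\lesssim v_0^{2-r}$ are all $o(n^{-1/2})$.

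Write $v=v_J$ and $f=f_v$. For a gap $[s,t]$ of length $\tau$, define

$$\zeta=f(Y_t)-U_t^2-\int_s^tF_u(f)\,du.$$

It remains to show that the sum of $\zeta$ over all gaps is $o(n^{-1/2})$ in $L^1$. Because $r<4/3$,

$$v^{-r}/n=o(n^{-1/2}),\qquad v^{4-r}=o(n^{-1}),\qquad(nv^2)^{-3}=o(n^{-1/2}).\tag{19}$$

Condition on the times. We have $E_sU_t^2=E_s\int_s^t(c_u+2b_uU_u)\,du$ and $|f'(Y_u)-2U_u|\lesssim(|Z_u|\wedge v)+U_u^2/v$. Also, $e(\tau,v)\lesssim(\tau/v^2)^3$. Lemmas A.1 and A.2 with $h=\tau$ therefore give

$$E|E_s\zeta|\lesssim\tau\{(\tau v^{2-r})^{1/2}+\tau v^{-r}+(\tau/v^2)^3\}.$$

By (17) and (19), the expected sum of these bounds is $o(n^{-1/2})$.

Next, Taylor's formula for $|Z_t|\le v$, and the bound $|f|\lesssim v^2$ otherwise, give

$$|f(Y_t)-U_t^2|\lesssim|U_t|(|Z_t|\wedge v)+(Z_t^2\wedge v^2)+|U_t|^3/v.$$

By Lemma A.1 and the Cauchy–Schwarz inequality,

$$E\zeta^2\lesssim\tau(\tau v^{4-r})^{1/2}+\tau v^{4-r}+\tau^3v^{-2}+\tau^2v^{4-2r}.$$

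By (17) and (19), the expected sum of these bounds is $o(n^{-1})$. The variables $\zeta-E_s\zeta$ for different gaps are orthogonal, so their sum is $o(n^{-1/2})$ in $L^2$. All the bounds are uniform over $\mathcal S_r^0$. □

PROOF OF COROLLARY 1. We have $(2-r)/2>1/2$ exactly when $r<1$, and $2(2-r)/(4-r)>1/2$ exactly when $r<4/3$. At either endpoint, the corresponding risk is of order $(L/n)^{1/2}$. For $1<r<2$, both $2/(4-r)$ and $3/(10-4r)$ exceed $1/2$. The assertions now follow from Theorems 1 and 2. □
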